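\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ol}{\overline}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\soft}{soft}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dec}{dec}
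\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\KL}{KL}

\title{Smooth Nash Equilibria: Constant-Time Sampling\\ and Nearly Tight Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a $\sigma$-smooth Nash equilibrium of an $m$-player, $n$-action game, no player gains by deviating to a strategy with mass at most $1/(\sigma n)$ on every action. The equilibrium is \emph{strong} if the strategies played obey the same bound, and \emph{weak} if this is not required. For constant parameters, Daskalakis, Golowich, Haghtalab and Shetty found weak $\ep$-approximate equilibria in constant time, and strong ones in time $n^{O(m^4\log(m/\sigma)/\ep^2)}$.

We show that a strong equilibrium can be sampled in time independent of $n$, and written out with $O(n)$ further payoff queries. The algorithm makes $\sigma^{-m}\poly(m,1/\ep,\log(1/\sigma))$ queries. We prove that this is optimal up to the logarithmic factor: for each fixed $m$ and small enough constant $\ep$, every randomized algorithm needs $\Omega(\sigma^{-m})$ queries, even for weak equilibria. Taking $\sigma=1/n$ shows that the randomized query complexity of approximate Nash equilibrium is $\Theta(n^m)$. For two players the previous lower bound was $n^{2-o(1)}$. When $\ep$ may not depend on $m$, we prove a lower bound of $\sigma^{-(1-\gamma)m}$ for every $\gamma>0$, and show that some loss $\gamma$ is unavoidable.
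\end{abstract}

\section{Introduction}

Approximate Nash equilibria are expensive to find. With two players, $n$ actions and a small constant error, the best known algorithm takes quasipolynomial time \cite{LMM03}, and every algorithm must read $n^{2-o(1)}$ payoffs \cite{GR18}. With $m$ players and two actions each, $2^{\Omega(m)}$ payoffs must be read \cite{Bab16,CCT17,Rub16}.

\paragraph{Smooth Nash equilibria.} Daskalakis, Golowich, Haghtalab and Shetty \cite{DGHS24} proposed a relaxation that avoids the dependence on $n$ and still has the players act independently. Call a strategy \emph{$\sigma$-smooth} if it gives no action more than $1/(\sigma n)$ of its mass. A profile is a \emph{weak} $\ep$-approximate $\sigma$-smooth Nash equilibrium if no smooth deviation gains more than $\ep$. It is \emph{strong} if its own strategies are smooth as well. At $\sigma=1/n$ both notions are the usual $\ep$-approximate Nash equilibrium.

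The main algorithms of \cite{DGHS24} find weak equilibria in time independent of $n$, and strong equilibria in time $n^{O(m^4\log(m/\sigma)/\ep^2)}$. That paper asks whether a strong equilibrium can be sampled in sublinear time, whether the exponent $m^4$ can be lowered, and what the right lower bounds are.

\paragraph{Our contributions.} We answer the first two questions affirmatively, and determine the dependence of the query complexity on $\sigma$ up to a polylogarithmic factor. Let $\delta$ be the failure probability, and write $\Lambda=\log(2m/(\sigma\ep\delta))$.
\begin{itemize}
\item A \emph{strong} equilibrium can be sampled in time independent of $n$ (Theorem~\ref{thm:time}), using $O(\sigma^{-m}m^8\Lambda^4/\ep^6)$ queries (Theorem~\ref{thm:query}). Both bounds improve on those known for \emph{weak} equilibria.
\item A strong equilibrium can be found deterministically in time $n^{O(m)}$ times a function of $m,\sigma,\ep$. It can also be found in time $n^{O(m^2\log(2/\sigma)/\ep^2)}$ (Theorem~\ref{thm:det}).
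\item For each fixed $m$ there is a constant $\ep$ for which $\Omega(\sigma^{-m})$ queries are necessary (Theorem~\ref{thm:lb}). Hence approximate Nash equilibrium has randomized query complexity $\Theta(n^m)$ (Corollary~\ref{cor:nash}).
\item For each $\gamma>0$ there is a constant $\ep$ for which $\sigma^{-(1-\gamma)m}$ queries are necessary for all $m$ simultaneously (Theorem~\ref{thm:lb-all}). This fails for $\gamma=0$ (Proposition~\ref{prop:tremble}).
\end{itemize}
The lower bounds are unconditional. Table~\ref{tab} compares our results with earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.9}
\begin{tabular}{|l|c|c|}
\hline
 & Earlier work & This paper\\ \hline
Queries, upper bound & $m\big(\frac{m\Lambda^2}{\ep^2\sigma}\big)^{m+1}$ \ $\dagger$ & $\sigma^{-m}m^8\Lambda^4/\ep^6$ \ $\star$\\ \hline
Lower bound, fixed $m$ & $\sigma^{-2+o(1)}$ \cite{GR18} & $\Omega(\sigma^{-m})$\\ \hline
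Lower bound, all $m$ & $2^{\Omega(m)}$ \cite{Rub16} & $\sigma^{-(1-\gamma)m}$\\ \hline
Randomized time & $\big(\frac{m\log(1/\delta)}{\sigma\ep}\big)^{O(m^2\Lambda'/\ep^2)}$ \ $\dagger$ & $\big(\frac{2m\log(2/\delta)}{\sigma\ep}\big)^{O(m^2\log(2/\sigma)/\ep^2)}$ \ $\star$\\ \hline
Deterministic time, strong & $n^{O(m^4\log(m/\sigma)/\ep^2)}$ & $n^{O(m)}\big(\frac{2}{\sigma\ep}\big)^{O(m^3\log(2/\sigma)/\ep^2)}$\\ \hline
\end{tabular}
\caption{Summary of results. The earlier upper bounds are from \cite{DGHS24}, and $\Lambda'=\log(m/(\delta\sigma))$. $\dagger$: finds a weak equilibrium. $\star$: finds a weak equilibrium and a sampler for a strong one.}
\label{tab}
\end{table}

\subsection{Connections to Earlier Work}

\paragraph{Query lower bounds.} For two players and constant $\ep$, Fearnley and Savani \cite{FS16} proved an $\Omega(n^2)$ bound against deterministic algorithms. Their randomized $\Omega(n^2)$ bound needs $\ep=O(1/n)$. The closest work to ours is that of G\"o\"os and Rubinstein \cite{GR18}, whose $n^{2-o(1)}$ bound holds in the stronger communication model. Our bounds concern queries only. We follow their route from End-of-Line through Brouwer fixed points to an imitation game \cite{MT05,Bab16}, and we use their idea of splitting the name of a vertex among the players.

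Two steps are new. The first is a linear lower bound for End-of-Line in a bounded-degree host graph on $N$ vertices, where \cite{GR18} obtain $\tilde\Omega(N)$. A linear bound for the related Tseitin problem is due to G\"o\"os, Jain and Watson \cite{GJW18}. Our proof combines a closure operation on expanders with a switching count in the style of Aaronson's relational adversary method \cite{Aar06}. The second is to play the imitation game on a nonpositively curved square complex instead of a Euclidean cube. The complex has a net of linear size, so the reduction loses only a constant factor. Our map on it adapts those of Lin and Sternfeld \cite{LS85} and Hirsch, Papadimitriou and Vavasis \cite{HPV89}. The use of codes for many players comes from \cite{Rub16}, and matching pennies is a standard way to make a player mix between tasks \cite{CDT09}.

\paragraph{Algorithms.} We combine several known techniques: entropic updates on smooth distributions \cite{BHK09}, subsampling of dense problems \cite{AFKK03}, the energy argument of Frieze and Kannan \cite{FK99}, and correlation rounding \cite{RT12,BH13}. Harrow, Natarajan and Wu \cite{HNW16} applied the last of these to Nash equilibria. For $m=2$ and $\sigma=1/n$, Theorem~\ref{thm:det} recovers the running time of \cite{LMM03}. Golowich \cite{Gol26} showed that its exponent is essentially optimal, including in $\ep$, under the PCP and exponential-time conjectures for \textsf{PPAD}. Christ, Reichman and Shafer \cite{CRS25} study how to verify a given strong smooth equilibrium with the help of a prover.

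\paragraph{Organization.} Section~\ref{sec:structure} shows that strong equilibria have short descriptions. Section~\ref{sec:query} finds such a description with few queries, and Section~\ref{sec:time} treats running time. Section~\ref{sec:hard} contains the lower bounds, and Section~\ref{sec:open} lists what remains open. Proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}

A game with $m\ge2$ players and $n$ actions is a tuple $A$ of payoff functions $A_1,\dots,A_m:[n]^m\to[0,1]$. We extend functions on $[n]^m$ multilinearly to mixed strategies, and write $x_{i:j}=(x_i,\dots,x_j)$. Let $\Delta^n$ be the set of distributions on $[n]$, and $\mu_n$ the uniform one. Throughout, $\sigma\in[1/n,1]$ and $\ep,\delta\in(0,1)$. Logarithms are natural, and $C$ denotes a large absolute constant.

\begin{definition}[Smooth Nash equilibria \cite{DGHS24}]
The \emph{smooth} strategies are the elements of $\K_{\sigma,n}=\{x\in\Delta^n:\|x\|_\infty\le1/(\sigma n)\}$. The \emph{regret} of a profile $x$ is
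\[
\reg_A(x)=\max_{i\in[m]}\ \max_{x_i'\in\K_{\sigma,n}}\big(A_i(x_i',x_{-i})-A_i(x)\big).
\]
The profile is a \emph{weak $\ep$-approximate $\sigma$-smooth Nash equilibrium} if $\reg_A(x)\le\ep$. It is \emph{strong} if, in addition, every $x_j$ is smooth.
\end{definition}

Every game has a strong equilibrium with $\ep=0$, by Rosen's theorem \cite{Ros65}. Moving one strategy by $\beta$ in $\ell_1$ changes the regret by at most $\beta$.

\paragraph{Model.} A query returns one entry $A_i(a)$. Running times count real arithmetic operations (including $\exp$ and $\log$), operations on indices, and random draws at unit cost. Linear programs are only solved on rational data.

Except in the lower bounds, we may assume that $\sigma$ is rational with denominator $O(1/(\sigma\ep))$. Indeed, round $\sigma$ up to a multiple $\sigma'$ of $1/\lceil2/(\sigma\ep)\rceil$. Every $\sigma$-smooth strategy is within total variation distance $1-\sigma/\sigma'\le\ep/2$ of a $\sigma'$-smooth one, so it suffices to solve the problem for $\sigma'$ and $\ep/2$.

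We use Bernstein's inequality in the following form. If $Z_1,\dots,Z_M$ are i.i.d.\ in $[0,K]$ with mean at most $1$, and $\beta\le1$, then
\begin{equation}\label{eq:bern}
\Pr\Big(\Big|\tfrac1M\textstyle\sum_sZ_s-\E Z_1\Big|>\beta\Big)\le2\exp\big(-M\beta^2/(3K)\big).
\end{equation}

\section{Structure of Strong Smooth Equilibria}\label{sec:structure}

A smooth strategy has at least $\sigma n$ actions in its support, so a sublinear algorithm cannot list it. We describe it through the payoffs instead. For $w\in\R^n$, let $\soft(w)$ maximize $\ip xw-\KL(x\|\mu_n)$ over $x\in\K_{\sigma,n}$. The optimality conditions give
\begin{equation}\label{eq:soft}
\soft(w)_a=\tfrac1n\min\{1/\sigma,\ e^{w_a-\theta}\}
\end{equation}
for a normalizing constant $\theta$, which can be found by sorting $w$. Set
\[
\eta=\ep/30,\qquad T=\lceil4m^2\log(2/\sigma)/\eta^2\rceil,\qquad f_{i,a'}(a)=A_i(a',a_{-i})-A_i(a).
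\]

\begin{definition}[Records]
A \emph{record} $\omega$ is a list of tuples $(i,a',b,c)\in[m]\times[n]\times[n]^m\times[n]^m$. It defines \emph{scores} $w_j^\omega\in\R^n$ and a smooth profile $x^\omega$ by
\[
w_j^\omega(a)=-\frac\eta m\sum_{(i,a',b,c)\in\omega}f_{i,a'}(b_{1:j-1},a,c_{j+1:m}),\qquad x_j^\omega=\soft(w_j^\omega).
\]
\end{definition}

The first lemma turns any strong approximate equilibrium into one with a short record.

\begin{lemma}[Descent]\label{lem:descent}
Let $y$ be a smooth profile with $\reg_A(y)\le\ep_0$. Start from the empty record. In each step, either stop, or choose $i$ and a smooth $x_i'$ with $A_i(x_i',x_{-i}^\omega)-A_i(x^\omega)\ge\ep_0+\eta$ and append $(i,a',b,c)$ to $\omega$, where $a'\sim x_i'$, $b\sim x^\omega$ and $c\sim y$ are independent. However the choices are made, the expected number of tuples appended is at most $T/2$.
\end{lemma}

A record found in a random subgame also describes a profile of the whole game. Given maps $S_j:[N]\to[n]$, define the $N$-action game $A^S$ by $A_i^S(r)=A_i(S_1(r_1),\dots,S_m(r_m))$. Applying these maps to the actions in a record $\omega$ of $A^S$ gives a record $S(\omega)$ of $A$.

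\begin{lemma}[Lifting]\label{lem:lift}
Let $N=\Theta(m^5\Lambda^2/(\sigma\ep^4))$, with a large enough constant, and let the values $S_j(r)$ be independent and uniform in $[n]$. With probability at least $1-\delta/4$, every record $\omega$ of $A^S$ of length at most $T$ satisfies
\[
\reg_A(x^{S(\omega)})\le\reg_{A^S}(x^\omega)+\eta.
\]
\end{lemma}

Finally, a player can act on a record without looking at all $n$ actions. Put $N'=\lceil16m^2/(\sigma\ep^2)\rceil$. Player $j$'s \emph{sampler} draws a uniformly random map $R:[N']\to[n]$, draws $r\sim\soft(w_j^\omega\circ R)$, and plays $R(r)$. Let $\tilde x_j^\omega$ be the law of this action. Different players use independent randomness.

\begin{lemma}[Sampling]\label{lem:sample}
If $\reg_A(x^\omega)\le\ep/2$, then $\tilde x^\omega$ is a strong $(3\ep/4)$-approximate equilibrium. Moreover, with probability at least $1-\delta/4$, the empirical distributions of $\lceil Cm\Lambda/\ep^2\rceil$ samples per player form a weak $\ep$-approximate equilibrium.
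\end{lemma}

\section{Query Complexity of Smooth Nash Equilibria}\label{sec:query}

\begin{theorem}\label{thm:query}
There is a randomized algorithm that makes $O(\sigma^{-m}m^8\Lambda^4/\ep^6)$ queries and, with probability at least $1-\delta$, outputs both of the following.
\begin{enumerate}
\item A weak $\ep$-approximate $\sigma$-smooth Nash equilibrium.
\item A record $\omega$ of length $O(m^2\log(2/\sigma)/\ep^2)$ such that $x^\omega$ and $\tilde x^\omega$ are strong $\ep$-approximate $\sigma$-smooth Nash equilibria.
\end{enumerate}
A sample from $\tilde x_j^\omega$ costs $O(m^4\Lambda/(\sigma\ep^4))$ queries. Writing out $x^\omega$ costs $O(nm^3\Lambda/\ep^2)$ queries.
\end{theorem}

The linear dependence on $n$ in the last bound is necessary \cite[Section 4]{DGHS24}.

By Lemma~\ref{lem:lift} it is enough to solve a random subgame, but reading all of it would cost $N^m$ queries. We read a sparse random set of entries, which estimates the payoff of every smooth profile at once. For a smooth profile $z$ of $A^S$, let $h_z(r)=\prod_jNz_j(r_j)$. This is the density of $z$ with respect to the uniform distribution, and it is at most $\sigma^{-m}$. The resulting estimator $\hat A$ has unbounded entries, so we solve a sequence of bounded games $B$ and use $\hat A$ only to test them.

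\begin{framed}
\noindent\textbf{Algorithm 1: \texttt{SampleAndLift}}
\begin{enumerate}
\item Draw $S$ as in Lemma~\ref{lem:lift}, with $\sigma N$ an integer. Draw $M=\lceil C\sigma^{-m}\,m\sigma N\Lambda/\eta^2\rceil$ independent uniform profiles $r^s\in[N]^m$, and query all $m$ payoffs at each. Define
\[
\hat A_i(z)=\frac1M\sum_{s=1}^MA_i^S(r^s)\,h_z(r^s).
\]
\item Set $B_1=\dots=B_m=0$ on $[N]^m$. Repeat at most $1+\lceil m\sigma^{-m}/\eta^2\rceil$ times:
\begin{enumerate}
\item Compute a strong $\eta$-approximate equilibrium $y$ of $B$ (Lemma~\ref{lem:lp}). If $\reg_{\hat A}(y)\le7\eta$, go to step 3.
\item Let $i,y_i'$ attain $\reg_{\hat A}(y)$. Choose $z\in\{y,(y_i',y_{-i})\}$ and $\xi\in\{\pm1\}$ with $\xi(\hat A_i(z)-B_i(z))>3\eta$. Add $\xi\eta\sigma^mh_z$ to $B_i$, and clip the entries to $[0,1]$.
\end{enumerate}
\item Make at most $\lceil\log_2(4/\delta)\rceil$ attempts at the following. Run the process of Lemma~\ref{lem:descent} in $A^S$ with this $y$, always choosing the deviation that attains $\reg_{\hat A}(x^\omega)$. As soon as $\reg_{\hat A}(x^\omega)\le12\eta$, return $S(\omega)$. Abandon the attempt if this has not happened after $T$ steps.
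\end{enumerate}
If either loop runs out, return the empty record.
\end{framed}

\section{Efficient Algorithms for Strong Smooth Equilibria}\label{sec:time}

The games in step 2 are given explicitly. We solve them with a linear program over several exchangeable rounds of play. After conditioning on the earlier rounds, one of the rounds is nearly a product distribution.

\begin{lemma}\label{lem:lp}
Let $N\ge2$, and let $\sigma\ge1/N$ be rational with denominator $\poly(N/\eta)$. A strong $\eta$-approximate $\sigma$-smooth Nash equilibrium of an $m$-player, $N$-action game can be found deterministically in time $N^{O(m^2\log(2/\sigma)/\eta^2)}$.
\end{lemma}

\begin{theorem}[Constant-time sampling of strong equilibria]\label{thm:time}
The algorithm of Theorem~\ref{thm:query} runs in time
\[
\Big(\frac{2m\log(2/\delta)}{\sigma\ep}\Big)^{O(m^2\log(2/\sigma)/\ep^2)}.
\]
After that, a sample from $\tilde x_j^\omega$ takes time $\sigma^{-1}\poly(m,1/\ep,\Lambda)$, and writing out $x^\omega$ takes time $n\log n\cdot\poly(m,1/\ep,\Lambda)$.
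\end{theorem}

The descent of Lemma~\ref{lem:descent} can also be run without knowing $y$, by trying every $c$ in a small pairwise independent pool. This gives a deterministic algorithm whose running time is a fixed polynomial in the input size, times a factor independent of $n$.

\begin{theorem}[Deterministic algorithms]\label{thm:det}
A strong $\ep$-approximate $\sigma$-smooth Nash equilibrium can be found deterministically in time
\[
\min\Big\{n^{O(m^2\log(2/\sigma)/\ep^2)},\ \ n^{O(m)}\big(\tfrac2{\sigma\ep}\big)^{O(m^3\log(2/\sigma)/\ep^2)}\Big\}.
\]
\end{theorem}

\section{Hardness Results for Smooth Equilibria}\label{sec:hard}

Let $Q(m,n,\sigma,\ep)$ be the least worst-case number of queries with which a randomized algorithm finds a weak $\ep$-approximate $\sigma$-smooth Nash equilibrium with probability at least $2/3$ in every game.

\begin{theorem}[Fixed number of players]\label{thm:lb}
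For every $m\ge2$ there are $\ep_m,c_m>0$ such that
\[
Q(m,n,\sigma,\ep_m)\ge c_m\sigma^{-m}\qquad\text{whenever }1/n\le\sigma\le c_m.
\]
\end{theorem}

Taking $\sigma=1/n$, and comparing with the algorithm that reads the whole game, gives the following.

\begin{corollary}\label{cor:nash}
For fixed $m\ge2$ and $\ep\le\ep_m$, the randomized query complexity of $\ep$-approximate Nash equilibrium in $m$-player, $n$-action games is $\Theta(n^m)$.
\end{corollary}

\begin{theorem}[Any number of players]\label{thm:lb-all}
For every $\gamma\in(0,1)$ there are $\ep,\sigma_0>0$ such that
\[
Q(m,n,\sigma,\ep)\ge\sigma^{-(1-\gamma)m}\qquad\text{whenever }m\ge2\text{ and }1/n\le\sigma\le\sigma_0.
\]
\end{theorem}

The exponent really does drop below $m$ when $\ep$ is fixed and $m$ is large. In particular, Theorem~\ref{thm:lb-all} requires $\ep=O(\gamma)$.

\begin{proposition}\label{prop:tremble}
For each $\ep$, all large enough $m$ and all $n\ge2$,
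\[
Q(m,n,1/n,\ep)=O\big(m^22^m\ep^{-2}\,n^{(1-\ep/6)m}\log n\big).
\]
\end{proposition}

Both lower bounds come from one reduction, in three steps.

\subsection{Finding the sink of a flow}

Fix $d=10^4$. By Friedman's theorem \cite{Fri08}, for all large $q$ there is a simple $d$-regular graph $H$ on $[q]$ whose nontrivial eigenvalues have absolute value at most $2\sqrt{d-1}+1\le d/40$. Let $G$ be the graph on $V=[q]^m$ in which $v\sim v'$ when $v_j\sim v_j'$ in $H$ for all $j$. It is regular of degree $D=d^m$. Let $E$ be its set of \emph{arcs}, that is, its edges taken in both directions, and fix $s\in V$.

A \emph{flow with sink $t$} is a set $P\subseteq E$ such that
\[
\mathrm{indeg}_P(v)-\mathrm{outdeg}_P(v)=\one[v=t]-\one[v=s]\qquad\text{for all }v\in V.
\]
We allow $t=s$. A \emph{vertex query} reveals which arcs at a vertex belong to $P$.

\begin{lemma}\label{lem:flow}
Let $P$ be uniform over all flows, with any sink. An algorithm that makes at most $q^m/80$ vertex queries queries the sink of $P$ with probability at most $1/4$.
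\end{lemma}

\subsection{From flows to fixed points}

Player $j$ will hold the $j$th coordinate of a vertex, a short label, and a phase in $\Z_4$. We use two settings of a code distance $\beta$ and a label alphabet size $L$:
\[
\text{(I)}\ \ \beta=1/m,\ \ L=d+1;\qquad\qquad\text{(II)}\ \ \beta\in(0,1/2],\ \ L=1+\big\lceil(4(d+1)q^\beta)^2\big\rceil.
\]
Let $H'$ be the graph on $[q]\times[L]\times\Z_4$ in which $(v,l,p)\sim(v',l',p')$ when $p'=p\pm1$ and $v'$ is equal or adjacent to $v$ in $H$. It is bipartite, and has degree $O(L)$. Let $X$ be the set of vectors with entries in $[0,1]$, indexed by the vertices of $H'$, whose support lies within one edge of $H'$. Thus $X$ is a union of $O(qL^2)$ unit squares. For $z,z'\in X^m$ put
\[
\dist(z,z')=\frac1m\sum_j\|z_j-z_j'\|_1.
\]

\begin{lemma}\label{lem:map}
In either setting, every flow determines a map $F:X^m\to X^m$ with these properties.
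\begin{enumerate}
\item[(a)] $\|F_j(z)-F_j(z')\|_1\le(C/\beta)\dist(z,z')$ for all $j,z,z'$.
\item[(b)] $F(z)$ can be evaluated with $C$ vertex queries.
\item[(c)] If $\dist(z,F(z))<\beta/32$, then the sink is among at most four vertices that can be computed from $z$ without queries.
\item[(d)] In setting (I), $\supp F_j(z)\subseteq\mathcal N_j(z_j)$. Here $\mathcal N_j(z_j)$ consists of the vertices within distance $2$ of $\supp z_j$ in $H'$, together with one vertex that depends on neither $z$ nor the flow.
\end{enumerate}
\end{lemma}

\subsection{From fixed points to games}

In an imitation game, a player is penalized by the squared distance from a random target. In Euclidean space this forces the player to concentrate near the mean of the target. Although $X$ is not convex, it is nonpositively curved in its intrinsic metric, and the same argument works with barycenters in place of means.

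With many players, the code lets player $j$ compute its target from the other players' actions alone. With few players it also needs its own coordinate, so each player spends part of the time holding a copy of a neighbor's coordinate.

\begin{lemma}\label{lem:game}
Consider setting (I), or setting (II) with $m\ge m_0(\beta)$. There are constants $\ep_\beta,C_\beta>0$, depending only on $\beta$, such that every flow determines an $m$-player game with these properties.
\begin{enumerate}
\item[(a)] The action sets do not depend on the flow, and have size at most $C_\beta qL^2$.
\item[(b)] Each payoff can be computed from at most one evaluation of $F$.
\item[(c)] From any $\ep_\beta$-approximate Nash equilibrium one can draw, without queries, a random $z\in X^m$ with $\E\dist(z,F(z))<\beta/320$.
\end{enumerate}
\end{lemma}

\section{Discussion and Open Problems}\label{sec:open}

For fixed $m$ and small constant $\ep$, the query complexity is $\Theta(\sigma^{-m})$ when $\sigma=\Theta(1/n)$, and $\tilde\Theta(\sigma^{-m})$ in general. We leave the following questions open.
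\begin{itemize}
\item \textbf{The logarithmic factor.} When $n$ is much larger than $1/\sigma$, our bounds differ by a factor of $\log^4(1/\sigma)$. We do not know whether some such factor is necessary.
\item \textbf{Dependence on $\ep$.} We have no lower bound that matches the factor $\poly(1/\ep)$ in Theorem~\ref{thm:query}. We also have not determined the best relation between $\ep$ and $\gamma$ in Theorem~\ref{thm:lb-all}.
\item \textbf{Running time with many players.} The exponent in Theorem~\ref{thm:time} is quadratic in $m$. For Nash equilibria it can be made nearly linear \cite{BBP17}. Is that possible for strong smooth equilibria?
\item \textbf{Communication.} Does the bound $\Omega(n^2)$ for two players also hold in the model of \cite{GR18}?
\end{itemize}

\appendix

\section{Proofs from Section~\ref{sec:structure}}

\subsection{Proof of Lemma~\ref{lem:descent}}

Let $\psi(w)$ be the maximum of $\ip xw-\KL(x\|\mu_n)$ over $\K_{\sigma,n}$. By Pinsker's inequality this objective is $1$-strongly concave in $\ell_1$, so its value at $x$ is at most $\psi(w)-\frac12\|x-\soft(w)\|_1^2$. Adding $\ip xv$ and maximizing over $x$ gives
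\[
\psi(w+v)\le\psi(w)+\ip{\soft(w)}v+\tfrac12\|v\|_\infty^2.
\]
For $w=(w_1,\dots,w_m)$ define $\Phi(w)=\sum_j(\psi(w_j)-\ip{y_j}{w_j})$. Then $\Phi(0)=0$. Also $\Phi\ge-m\log(1/\sigma)$, since $\KL(y_j\|\mu_n)\le\log(1/\sigma)$. With $x_j=\soft(w_j)$, any $g_1,\dots,g_m\in[-1,1]^n$ satisfy
\begin{equation}\label{eq:pot}
\Phi\big(w-\tfrac\eta mg\big)\le\Phi(w)-\frac\eta m\sum_j\ip{x_j-y_j}{g_j}+\frac{\eta^2}{2m}.
\end{equation}
By telescoping, every $f:[n]^m\to\R$ satisfies
\begin{equation}\label{eq:tele}
\sum_j\ip{x_j-y_j}{f(x_{1:j-1},\cdot,y_{j+1:m})}=f(x)-f(y).
\end{equation}

One step of the process uses $g_j=f_{i,a'}(b_{1:j-1},\cdot,c_{j+1:m})$. Put $f=\E_{a'\sim x_i'}f_{i,a'}$. Given the past, the sum in \eqref{eq:pot} has expectation $f(x)-f(y)\ge(\ep_0+\eta)-\ep_0=\eta$. So each step lowers $\Phi$ by at least $\eta^2/(2m)$ in expectation. By optional stopping, the expected number of steps is at most $2m^2\log(1/\sigma)/\eta^2\le T/2$. \qed

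\subsection{Proof of Lemma~\ref{lem:lift}}

Put $\beta=\eta/(8m)$ and fix a record $\omega$ of $A^S$. Condition on the values $S_j(r)$ at the indices that occur in $\omega$, of which there are at most $3T$ per player. This fixes $x=x^{S(\omega)}$. It also fixes a player $i$ and a smooth deviation $x_i'$ that attain $\reg_A(x)$.

For a smooth strategy $z_j$ on $[n]$, define its \emph{restriction} $\hat z_j(r)=nz_j(S_j(r))/N$. Its entries lie in $[0,1/(\sigma N)]$. Call $\tilde z_j\in\K_{\sigma,N}$ a \emph{completion} of $z_j$ if $\tilde z_j\ge\hat z_j$ or $\tilde z_j\le\hat z_j$ coordinatewise. A completion always exists, and satisfies
\begin{equation}\label{eq:complete}
\|\tilde z_j-\hat z_j\|_1=\big|1-\|\hat z_j\|_1\big|.
\end{equation}
Since $w_j^\omega=w_j^{S(\omega)}\circ S_j$, the vectors $x_j^\omega$ and $\hat x_j$ both have the form \eqref{eq:soft} with the same scores, and differ only in $\theta$. Hence $x_j^\omega$ is a completion of $x_j$. Choose a completion $\tilde x_i'$ of $x_i'$ as a function of $S_i$.

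Fix $z_j$ and $u\in[0,1]^n$. The quantity $\ip{\hat z_j}{u\circ S_j}$ is an average of $N$ terms in $[0,1/\sigma]$. The unconditioned terms are i.i.d.\ with mean $\ip{z_j}u$. Replacing the conditioned terms by fresh copies changes the average by at most $3T/(\sigma N)\le\beta$. By \eqref{eq:bern}, the average is within $2\beta$ of $\ip{z_j}u$, except with probability $2e^{-\sigma N\beta^2/3}$. Apply this to $u$ and to the all-ones vector, and use \eqref{eq:complete}. Except with probability $4e^{-\sigma N\beta^2/3}$, we get
\begin{equation}\label{eq:onestep}
\big|\ip{\tilde z_j}{u\circ S_j}-\ip{z_j}u\big|\le4\beta.
\end{equation}

Now let $z$ be $x$ or $(x_i',x_{-i})$, and replace the strategies $z_j$ by the chosen completions for $j=1,\dots,m$ in turn. At step $j$, apply \eqref{eq:onestep} with $u=A_i(\tilde z_{1:j-1},\cdot,z_{j+1:m})$, where each $\tilde z_l$ is viewed as a strategy on $[n]$ through $S_l$. Given the conditioning, $u$ depends only on $S_1,\dots,S_{j-1}$, so it is independent of $S_j$. Therefore $|A_i^S(\tilde z)-A_i(z)|\le4m\beta=\eta/2$ for both choices of $z$, except with probability $8me^{-\sigma N\beta^2/3}$. These two inequalities give $\reg_{A^S}(x^\omega)\ge\reg_A(x)-\eta$.

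There are at most $(2mN^{2m+1})^T=\exp(O(m^3\Lambda^2/\ep^2))$ records of length at most $T$. The exponent here grows only logarithmically with the constant in $N$, while $\sigma N\beta^2=\Theta(m^3\Lambda^2/\ep^2)$ grows linearly with it. A union bound finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:sample}}

Write $x=x^\omega$ and $\tilde x=\tilde x^\omega$. The sampler picks each index $r$ with probability at most $1/(\sigma N')$, and each action occurs $N'/n$ times in $R$ on average. So $\tilde x_j$ is smooth.

Let $\hat x_j$ be the restriction of $x_j$ along $R$. As above, $\soft(w_j^\omega\circ R)$ is a completion of $x_j$. Pushing these two vectors forward by $R$ and averaging over $R$ gives $x_j$ and $\tilde x_j$ respectively. By \eqref{eq:complete},
\[
\|\tilde x_j-x_j\|_1\le\E\big|1-\|\hat x_j\|_1\big|\le(\sigma N')^{-1/2}\le\ep/(4m).
\]
The middle step holds because $\|\hat x_j\|_1$ is an average of $N'$ independent terms with mean $1$ and variance at most $1/\sigma$. Hence $\reg_A(\tilde x)\le3\ep/4$.

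The second claim follows the proof of \cite[Lemma 3.2]{DGHS24}. Let $\check x$ be the empirical profile from $k$ samples per player. For any $f:[n]^m\to[0,1]$ and $\lambda\in\R$, the bounded differences inequality gives $\E e^{\lambda(f(\check x)-f(\tilde x))}\le e^{\lambda^2m/(8k)}$. Put $\xi_a=A_i(a,\check x_{-i})-A_i(a,\tilde x_{-i})$. For $\lambda>0$, convexity gives
\[
\exp\Big(\lambda\max_{x'\in\K_{\sigma,n}}\ip{x'}\xi\Big)\le\frac1{\sigma n}\sum_ae^{\lambda\xi_a}.
\]
By Markov's inequality, each of $\max_{x'}\ip{x'}\xi$ and $A_i(\tilde x)-A_i(\check x)$ exceeds $\ep/8$ with probability at most $\sigma^{-1}e^{-k\ep^2/(32m)}$. Take a union bound over $i$. \qed

\section{Proof of Theorem~\ref{thm:query}}

\paragraph{The estimator.} For a fixed smooth profile $z$, the value $\hat A_i(z)$ is an average of $M$ i.i.d.\ terms in $[0,\sigma^{-m}]$ with mean $A_i^S(z)$. Since $\sigma N$ is an integer, $\K_{\sigma,N}$ has $\binom N{\sigma N}\le(e/\sigma)^{\sigma N}$ vertices. Apply \eqref{eq:bern} to every profile of vertices, and extend by multilinearity. With probability at least $1-\delta/4$,
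\begin{equation}\label{eq:est}
|\hat A_i(z)-A_i^S(z)|\le\eta\qquad\text{for all }i\text{ and all smooth }z.
\end{equation}
Assume that \eqref{eq:est} and the conclusion of Lemma~\ref{lem:lift} hold.

\paragraph{Step 2.} In step 2(b), the deviation $y_i'$ gains more than $7\eta$ under $\hat A$ and at most $\eta$ under $B$. So $z$ and $\xi$ exist. By \eqref{eq:est}, $\xi(A_i^S(z)-B_i(z))>2\eta$.

Consider $\sum_i\E_r(A_i^S(r)-B_i(r))^2$, with $r$ uniform. This is at most $m$ initially, and clipping cannot increase it. Since $\E_rh_z(r)^2\le\sigma^{-m}$, each update lowers it by at least
\[
2\eta\sigma^m\cdot2\eta-\eta^2\sigma^{2m}\cdot\sigma^{-m}=3\eta^2\sigma^m.
\]
So the loop reaches step 3, with $\reg_{A^S}(y)\le9\eta$.

\paragraph{Step 3.} Each chosen deviation gains more than $12\eta$ under $\hat A$, hence more than $10\eta$ in $A^S$. Lemma~\ref{lem:descent} applies with $\ep_0=9\eta$, so each attempt succeeds with probability at least $1/2$. With probability at least $1-\delta/4$ some attempt succeeds, and then $\reg_{A^S}(x^\omega)\le14\eta$. Lemma~\ref{lem:lift} gives $\reg_A(x^{S(\omega)})\le15\eta=\ep/2$. Lemma~\ref{lem:sample} now supplies the sampler and the weak equilibrium. The four failure probabilities sum to at most $\delta$.

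\paragraph{Queries.} Step 1 makes $mM=O(\sigma^{-m}m^7\Lambda^3/\ep^6)$ queries, and step 2 makes none. Each step of the descent updates $mN$ scores with two queries apiece, so step 3 makes $O(\Lambda TmN)=O(m^8\Lambda^4/(\sigma\ep^6))$. One sample costs at most $2TN'=O(m^4\Lambda/(\sigma\ep^4))$ queries, so the weak equilibrium costs $O(m^6\Lambda^2/(\sigma\ep^6))$. All the scores on $[n]$ cost at most $2mnT$. \qed

\section{Proofs from Section~\ref{sec:time}}

\subsection{Proof of Lemma~\ref{lem:lp}}

Round the payoffs down to multiples of $1/\lceil4/\eta\rceil$, and call the result $B$. This changes regrets by at most $\eta/4$. Let $k=1+\lceil8m\log(2/\sigma)/\eta^2\rceil$. We look for a joint distribution of $k$ action profiles $a^1,\dots,a^k\in[N]^m$ with two properties.
\begin{enumerate}
\item For each $j$, it is invariant under permuting $a_j^1,\dots,a_j^k$ while the other players' actions stay in place.
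\item For each $s\in[k]$ and each value of $a^{1:s-1}$ of positive probability, the conditional law $\nu$ of $a^s$ has smooth marginals $\nu_j$. Moreover $B_i(x_i',\nu_{-i})\le B_i(\nu)$ for all $i$ and all smooth $x_i'$.
\end{enumerate}
Independent draws from an exact strong equilibrium have both properties.

The conditions in item 2 are homogeneous in $\nu$, so they can be imposed on unnormalized conditional laws. By duality,
\[
\max_{x'\in\K_{\sigma,N}}\ip{x'}u=\min_{\theta\in\R}\Big\{\theta+\frac1{\sigma N}\sum_a(u_a-\theta)^+\Big\}.
\]
With auxiliary variables we therefore have a feasible rational linear program of size $N^{O(mk)}$. Solve it.

For $s<k$, the average of $\KL(\nu\|\nu_1\times\dots\times\nu_m)$ over the history $a^{1:s-1}$ equals
\[
\sum_jI(a_j^s;a_{1:j-1}^s\mid a^{1:s-1})=\sum_jI(a_j^k;a_{1:j-1}^s\mid a^{1:s-1})\le\sum_jI(a_j^k;a^s\mid a^{1:s-1}).
\]
The equality swaps $a_j^s$ and $a_j^k$. By the chain rule, the right-hand side sums over $s<k$ to $\sum_jI(a_j^k;a^{1:k-1})$. This is at most $m\log(1/\sigma)$, because $a_j^k$ has entropy at most $\log N$ and conditional entropy at least $\log(\sigma N)$.

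Hence some $s$ and some history give divergence at most $m\log(1/\sigma)/(k-1)\le\eta^2/8$. By Pinsker's inequality, that $\nu$ is within total variation distance $\eta/4$ of the product of its marginals. The marginals are smooth, and by item 2 their regret in $B$ is at most $\eta/2$. We find them by trying every history. \qed

\subsection{Proof of Theorem~\ref{thm:time}}

Algorithm 1 calls Lemma~\ref{lem:lp} $O(m\sigma^{-m}/\ep^2)$ times, with $N=\poly(m,1/\sigma,1/\ep,\log(2/\delta))$. Its other work is polynomial in $N^m$ and $M$. This gives the first bound. Sampling from $\tilde x_j^\omega$ and writing out $x_j^\omega$ require computing and sorting $N'$ and $n$ scores respectively. \qed

\subsection{Proof of Theorem~\ref{thm:det}}

The first bound is Lemma~\ref{lem:lp}, applied to the whole game. For the second, we use \eqref{eq:pot} with $\eta=\ep/2$ and with $y$ an exact strong equilibrium, which the algorithm does not know.

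\paragraph{The algorithm.} Take a prime $p\in[n^m,2n^m]$, and identify $[n]^m$ with a subset of $\Z_p$. Let $M=\lceil Cm^4\sigma^{-3m-2}/\ep^2\rceil$. If $M\ge p$, the only \emph{pool} is $[n]^m$. Otherwise each pair $(\zeta_0,\zeta_1)\in\Z_p^2$ defines a pool, consisting of those points $c^s=\zeta_0+s\zeta_1$ with $s\in[M]$ that lie in $[n]^m$.

For each pool, search the following tree to depth $\lceil2m^2\log(2/\sigma)/\eta^2\rceil$. A node holds scores $w$, which are zero at the root. Let $x_j=\soft(w_j)$. If $\reg_A(x)\le\ep$, output $x$. Otherwise let $i,x_i'$ attain the regret, and put $f=\E_{a'\sim x_i'}f_{i,a'}$. For each $c$ in the pool, create the child $w-\frac\eta mg^c$, where $g_j^c=f(x_{1:j-1},\cdot,c_{j+1:m})$.

There are at most $4n^{2m}$ pools, each node costs $n^{O(m)}$, and $\log M=O(m\log(2/(\sigma\ep)))$. So the running time is as claimed.

\paragraph{Correctness.} Put $J(c)=\sum_j\ip{x_j-y_j}{g_j^c}$. It is enough to find one pool in which every node that branches has some $c$ with $J(c)\ge\eta$. By \eqref{eq:pot}, $\Phi$ falls by $\eta^2/(2m)$ at each step along such choices, so that branch reaches an output within the depth bound. By \eqref{eq:tele}, $\E_{c\sim y}J(c)>\ep$. This settles the case $M\ge p$.

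For $M<p$, choose $(\zeta_0,\zeta_1)$ uniformly, so that the $c^s$ are uniform and pairwise independent. Let $y(c)=\prod_jy_j(c_j)$ on $[n]^m$ and $y(c)=0$ elsewhere, so that $p\,y(c)\le2\sigma^{-m}$. For a function $\varphi$ on $[n]^m$, define
\[
\mathrm{err}(\varphi)=\Big|\frac1M\sum_sp\,y(c^s)\varphi(c^s)-\E_{c\sim y}\varphi(c)\Big|.
\]
If $|\varphi|\le1$, a variance bound gives $\E\,\mathrm{err}(\varphi)\le\beta:=\sqrt{2\sigma^{-m}/M}$. Hence some pool satisfies
\[
\mathrm{err}(1)+\sum_{i,j}\E_{a',b}\ \mathrm{err}\big(c\mapsto f_{i,a'}(b_{1:j},c_{j+1:m})\big)\le2m^2\beta,
\]
where $a'$ and $b$ are uniform.

The $j$th term of $J$ is a difference of two averages of the functions $c\mapsto f_{i,a'}(b_{1:j},c_{j+1:m})$. Each average is over a distribution of $(a',b_{1:j})$ with density at most $\sigma^{-(m+1)}$. So at every node $\mathrm{err}(J)\le4m^2\beta\sigma^{-(m+1)}\le\ep/4$, and also $\mathrm{err}(1)\le1/2$. The weighted sum of $J$ over the pool is thus at least $3\ep/4$, and the total weight is at most $3/2$. Some $c$ in the pool has $J(c)\ge\ep/2=\eta$. \qed

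\section{Proofs from Section~\ref{sec:hard}}

\subsection{Proof of Lemma~\ref{lem:flow}}

We may assume that the algorithm is deterministic. The eigenvalues of $G$ are products of eigenvalues of $H$, so the nontrivial ones have absolute value at most $D/40$. A set $W\subseteq V$ therefore induces average degree at most $D|W|/|V|+D/40$. In particular,
\begin{equation}\label{eq:sparse}
\text{every set of at most $|V|/40$ vertices induces average degree at most $D/20$.}
\end{equation}

\paragraph{Reordering the queries.} We first modify the algorithm so that, on every input, it has this property:
\begin{quote}
$(*)$ Every vertex has at most $D/10$ neighbors that are queried before it. For a vertex that is never queried, this counts all its queried neighbors.
\end{quote}
Maintain a set $W$, initially empty. When the algorithm asks for a vertex outside $W$, add it to $W$. Then keep adding vertices that have more than $D/20$ neighbors in $W$, as long as there are any. Call the vertices just added a \emph{batch}. The batch is determined before any of its vertices is queried.

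Let $k\le|V|/80$ bound the number of original queries. If the number of extra vertices ever reached $k$, then $W$ would have at most $2k$ vertices and more than $kD/20$ edges, contradicting \eqref{eq:sparse}. So $|W|\le|V|/40$ throughout.

By \eqref{eq:sparse}, we can order a batch so that each vertex has at most $D/20$ earlier neighbors within it: put a vertex of minimum degree last, and recurse. Query the batch in this order. Between batches, a vertex outside $W$ has at most $D/20$ neighbors in $W$. This proves $(*)$. The modified algorithm queries every vertex that the original one does.

\paragraph{Switching.} Let $\mathcal I$ be the set of flows, which contains the empty flow. Let $\mathcal I_1$ be the set of flows whose sink is queried. For a flow $P$ with sink $t$, call an arc \emph{switchable} if it enters $t$ and is in $P$, or leaves $t$ and is not in $P$. There are $\mathrm{indeg}_P(t)+D-\mathrm{outdeg}_P(t)\ge D$ such arcs. Toggling a switchable arc $e$, with other endpoint $t'$, gives a flow $P'$ with sink $t'$.

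Suppose $P\in\mathcal I_1$. By $(*)$, at most $D/5$ arcs join $t$ to a vertex queried before $t$. So for at least $4D/5$ switchable arcs $e$, neither endpoint has been queried when the algorithm decides to query $t$. The run on $P'$ is identical up to that decision. Thus, in the run on $P'$, the arc $e$ joins the sink $t'$ to a vertex that is queried before it.

By $(*)$ again, each $P'$ has at most $D/5$ arcs of this kind. The map $(P,e)\mapsto(P',e)$ is injective, so $\frac45D|\mathcal I_1|\le\frac15D|\mathcal I|$. \qed

\subsection{Proof of Lemma~\ref{lem:map}}

We write $\one_u$ for a standard basis vector.

\paragraph{The line.} Add an extra arc $e_0$ with head $s$ and no tail. Put $E^+=E\cup\{e_0\}$, $P^+=P\cup\{e_0\}$ and $U=E^+\times\Z_4$. In $P^+$ every vertex is balanced, except that the sink $t$ has one extra incoming arc. Fix an order on $E^+$. At each vertex, declare the $r$th outgoing arc of $P^+$ to be the \emph{successor} of the $r$th incoming arc. Exactly one arc $e^*$ of $P^+$ has no successor, and $\head(e^*)=t$.

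Define a directed graph $\Gamma$ on $P^+\times\Z_4$. It has edges $(e,0)\to(e,1)\to(e,2)\to(e,3)$, and an edge $(e,3)\to(e',0)$ whenever $e'$ is the successor of $e$. Then $\Gamma$ consists of one path, from $u_0=(e_0,0)$ to $(e^*,3)$, together with disjoint cycles of length at least $4$. Querying the endpoints of $e$ reveals whether $(e,p)$ lies in $\Gamma$, and if so what its neighbors are.

Let $Y$ be the set of vectors in $[0,1]^U$ whose support lies within one edge of $\Gamma$. For $y\in[0,1]^U$ define
\[
\mathcal R(y)_u=\Big(y_u-\max\big(\{0\}\cup\{y_{u'}:u'\in\Gamma\text{ is neither equal nor adjacent to }u\}\big)\Big)^+
\]
for $u\in\Gamma$, and $\mathcal R(y)_u=0$ otherwise. Two nonadjacent vertices cannot both have positive values, and $\Gamma$ has no triangles. So $\mathcal R(y)\in Y$. Also $\mathcal R(y)\le y$, and $\mathcal R$ fixes $Y$ pointwise. The map $\mathcal R$ is $2$-Lipschitz in $\ell_\infty$. Since two points of $Y$ differ in at most four coordinates,
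\begin{equation}\label{eq:retract}
\|\mathcal R(y)-\mathcal R(y')\|_1\le8\|y-y'\|_\infty.
\end{equation}

\paragraph{Encoding.} We choose labels $\ell(e)\in[L]^m$ for $e\in E^+$, independently of the flow, so that the strings $\big((\head(e)_j,\ell(e)_j)\big)_{j\in[m]}$ of distinct arcs differ in at least $\beta m$ positions.

Each vertex is the head of at most $D+1\le(d+1)^m$ arcs. In setting (I) it suffices to give these arcs distinct labels. In setting (II), say that two arcs \emph{conflict} if their heads differ in fewer than $\beta m$ positions. Choose labels greedily, so that the labels of conflicting arcs differ in at least $m/2$ positions. An arc has at most $(d+1)^m2^mq^{\beta m}$ conflicts, and each excludes at most $2^mL^{m/2}$ labels. The product of these numbers is less than $L^m$, so the greedy choice succeeds.

Put $\phi_j(e,p)=(\head(e)_j,\ell(e)_j,p)$. Each $\phi_j$ maps edges of $\Gamma$ to edges of $H'$. Hence
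\[
\iota_j(y)=\sum_uy_u\one_{\phi_j(u)}
\]
maps $Y$ into $X$, and it is $1$-Lipschitz in $\ell_1$. Let $\iota=(\iota_1,\dots,\iota_m)$.

\paragraph{Decoding.} For $z_j\in X$, let $z_j^p$ keep only the coordinates of phase $p$. For $z\in X^m$ and $u=(e,p)\in U$, define
\[
\dec(z)_u=\Big(\max_{\xi\in[0,1]}\Big\{\xi-\frac1{\beta m}\sum_j\|z_j^p-\xi\one_{\phi_j(u)}\|_1\Big\}\Big)^+.
\]
This does not depend on the flow, and each coordinate is $(1/\beta)$-Lipschitz with respect to $\dist$.

At most one coordinate of each phase is positive. Otherwise, distinct $u,u'$ of the same phase, with maximizers $\xi,\xi'$, would satisfy
\[
\xi+\xi'>\frac1{\beta m}\sum_j\|\xi\one_{\phi_j(u)}-\xi'\one_{\phi_j(u')}\|_1\ge\xi+\xi'.
\]

Next, $\dec(\iota(y))=y$ for $y\in Y$. Indeed, $y$ has at most one positive coordinate of each phase. If $u$ is that coordinate, or if $y$ vanishes on the phase of $u$, then the formula reads $\max_\xi\{\xi-|\xi-y_u|/\beta\}=y_u$. The remaining coordinates vanish by the previous paragraph.

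So $\rho=\mathcal R\circ\dec$ maps $X^m$ to $Y$, and by \eqref{eq:retract},
\begin{equation}\label{eq:rho}
\rho(\iota(y))=y,\qquad\|\rho(z)-\rho(z')\|_1\le(8/\beta)\dist(z,z').
\end{equation}

\paragraph{A map on $Y$.} Identify the vectors $\pi\in Y$ with $\|\pi\|_1=1$ with the points of $\Gamma$, viewed as a metric graph with unit edges. Let $\sh_\tau(\pi)$ be the result of moving $\pi$ forward by $\tau$, or backward if $\tau<0$, stopping at the ends of the path. We have
\begin{equation}\label{eq:shift}
\|\sh_\tau(\pi)-\sh_{\tau'}(\pi')\|_1\le2\|\pi-\pi'\|_1+2|\tau-\tau'|.
\end{equation}
This is trivial if $\pi$ and $\pi'$ have disjoint supports. Otherwise their distance along $\Gamma$ is at most $\|\pi-\pi'\|_1$. A shift does not increase distance along $\Gamma$, and $\ell_1$ distance is at most twice distance along $\Gamma$.

For $y\in Y$, write $r=\|y\|_1$ and $\pi=y/r$. Put $\theta=\min\{2r,1\}$, and let $\tau$ be $16r-10$ clipped to $[-2,2]$. Define
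\[
g(y)=\mathcal R\big((1-\theta)\one_{u_0}+\theta\sh_\tau(\pi)\big),\qquad g(0)=\one_{u_0}.
\]
For two points $y,y'$ we have $|r-r'|\le\|y-y'\|_1$. If both are nonzero, then also $\theta\|\pi-\pi'\|_1\le2r\|\pi-\pi'\|_1\le4\|y-y'\|_1$. By \eqref{eq:shift} and \eqref{eq:retract}, $g$ is $O(1)$-Lipschitz in $\ell_1$.

We claim that $\|g(y)-y\|_1\ge1/4$ unless $\supp y$ contains a vertex $(e^*,p)$. There are four cases.
\begin{itemize}
\item $r\ge3/4$. Then $g(y)=\sh_2(\pi)$. If $\pi$ is at distance less than $2$ from the end of the path, then $\supp y$ consists of vertices $(e^*,p)$. Otherwise $g(y)$ and $y$ have disjoint supports.
\item $1/2\le r\le3/4$. Then $\|g(y)\|_1=1$, so the distance is at least $1/4$.
\item $r\le1/2$, and either $r=0$ or $\pi$ is within distance $2$ of $u_0$. Then $g(y)=\one_{u_0}$, so the distance is at least $1/2$.
\item $0<r\le1/2$, and $\pi$ is not within distance $2$ of $u_0$. Then $\supp g(y)\subseteq\{u_0\}\cup\supp\sh_{-2}(\pi)$, which is disjoint from $\supp y$. Also $g(y)_{u_0}\ge1-4r$. So the distance is at least $r+(1-4r)^+\ge1/4$.
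\end{itemize}

\paragraph{Conclusion.} Let $F=\iota\circ g\circ\rho$. Property (a) follows from the Lipschitz bounds above. For (b), note that $\dec(z)$ has at most four positive coordinates. Evaluating $\mathcal R$ and $g$ requires only a bounded number of steps in $\Gamma$ from these vertices and from $u_0$.

For (c), let $y=\rho(z)$. By \eqref{eq:rho}, $\rho(F(z))=g(y)$, and therefore $\|g(y)-y\|_1<1/4$. So $\supp y$, and with it $\supp\dec(z)$, contains some $(e^*,p)$. The heads of the at most four arcs occurring in $\supp\dec(z)$ thus include $t$.

For (d), let $\beta m=1$. Then $\dec(z)_u>0$ forces $\phi_j(u)\in\supp z_j$ for every $j$. The support of $g(y)$ lies within distance $2$ of $\supp y$ in $\Gamma$, apart from $u_0$. So (d) holds, with $\phi_j(u_0)$ as the additional vertex. \qed

\subsection{Proof of Lemma~\ref{lem:game}}

\paragraph{Barycenters.} Give $X$ the length metric $\dd$ induced by its Euclidean squares. We use two standard facts.
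\begin{itemize}
\item \emph{Gromov's link condition} \cite[Chapter II.5]{BH99}. A finite, simply connected complex of unit squares is a complete CAT(0) space if the link of every vertex is a simple triangle-free graph.
\item \emph{The variance inequality} \cite[Propositions 4.3 and 4.4]{Stu03}. A finitely supported random point $W$ of a complete CAT(0) space has a \emph{barycenter} $\ol W$, which satisfies $\E\,\dd(x,W)^2\ge\E\,\dd(\ol W,W)^2+\dd(x,\ol W)^2$ for all $x$.
\end{itemize}
The complex $X$ is star-shaped about $0$, hence simply connected. The link of $0$ is the bipartite graph $H'$, the link of $\one_v$ is a star, and the link of $\one_v+\one_{v'}$ is a single edge. So $X$ is CAT(0). Moreover,
\[
\tfrac12\|x-x'\|_1\le\|x-x'\|_2\le\dd(x,x')\le\|x-x'\|_1\le4.
\]
The first inequality holds because $x-x'$ has at most four nonzero coordinates. The third uses the path through the coordinatewise minimum of $x$ and $x'$.

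Let $1/\kappa$ be an integer, and let $X_\kappa$ be the set of points of $X$ whose coordinates are multiples of $\kappa$. Then $|X_\kappa|=O(qL^2/\kappa^2)$. Rounding the coordinates of $x$ down gives a point $\rd x\in X_\kappa$ with $\dd(x,\rd x)\le2\kappa$, and does not enlarge the support. The variance inequality now gives, for every $x\in X$,
\begin{align}
\dd(x,\ol W)^2&\le\E\,\dd(x,W)^2\le4\,\E\,\dd(x,W),\label{eq:bary1}\\
\dd(x,\ol W)^2&\le\E\,\dd(x,W)^2-\E\,\dd(\rd{\ol W},W)^2+16\kappa.\label{eq:bary2}
\end{align}

Below, $o(1)$ denotes a quantity that tends to $0$ as $\kappa\to0$ (and, in setting (II), as $m_0\to\infty$), with $\beta$ fixed. The convergence is uniform in $q$, in $m\ge m_0$, in the flow and in the equilibrium. It suffices to prove that $\E\dist(z,F(z))=o(1)$.

\paragraph{Setting (II).} Each player picks $z_j\in X_\kappa$ and receives $1-\dd(z_j,W_j)^2/16$. Here $W_j=F_j(0,z_{-j})$ is computed with $z_j$ replaced by $0$. Let $z$ be drawn from a $\kappa$-approximate equilibrium, and put $b_j=\ol{W_j}$.

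The point $W_j$ is independent of $z_j$, and deviating to $\rd{b_j}$ gains at most $\kappa$. So \eqref{eq:bary2} gives $\E\,\dd(z_j,b_j)^2\le32\kappa$. Hence $\E\dist(z,b)=o(1)$. Replacing $z_j$ by $0$ moves $z$ by at most $2/m$ in $\dist$, so Lemma~\ref{lem:map}(a) gives $\E\,\dd(W_j,F_j(b))=o(1)$. By \eqref{eq:bary1}, $\dd(b_j,F_j(b))=o(1)$. Finally,
\[
\E\dist(z,F(z))\le(1+C/\beta)\,\E\dist(z,b)+\dist(b,F(b))=o(1).
\]

\paragraph{Setting (I): the game.} Player indices are taken modulo $m$. An action of player $j$ consists of a \emph{role}, which is either writer or copier, a \emph{guess} of the role of player $j-1$, and the following data.
\begin{itemize}
\item A writer names a pair $(z_j,w_j)\in X_\kappa^2$ with $\supp w_j\subseteq\mathcal N_j(z_j)$.
\item A copier names a point $c_{j-1}\in X_\kappa$.
\end{itemize}
Since $H'$ has bounded degree in this setting, there are $O(q/\kappa^4)$ actions. The payoff of player $j$ is the sum of these terms:
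\begin{enumerate}
\item $+66$ if $j$ guesses the role of $j-1$ correctly, and $-66$ if $j+1$ guesses the role of $j$ correctly;
\item $-\dd(c_{j-1},w_{j-1})^2$ if $j$ is a copier and $j-1$ is a writer;
\item $-\dd(z_j,c_j)^2$ if $j$ is a writer and $j+1$ is a copier;
\item $-\kappa\,\dd(w_j,F_j(z))$ if all players are writers.
\end{enumerate}
Terms 2--4 sum to a number in $[-20,0]$. Rescaling the payoffs to $[0,1]$ changes the accuracy by a constant factor. We work in the unscaled game, and consider a $\kappa^2$-approximate equilibrium.

\paragraph{Setting (I): both roles are played.} Suppose player $j$ takes one role with probability more than $2/3$. Player $j+1$ gains at least $22$ per unit of probability that it moves to guessing this role. So it already guesses this role with probability at least $2/3$. Player $j$ can then switch away from the role, keeping its own guess, and gain at least $\frac23(22-20)>\kappa^2$. This is a contradiction. Hence every player takes each role with probability at least $1/3$.

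\paragraph{Setting (I): an approximate fixed point.} Draw $(z_j,w_j)$ from the strategy of player $j$ conditioned on writing. Draw $c_j$ from the strategy of player $j+1$ conditioned on copying. All these draws are independent. Write $\ol c=(\ol{c_1},\dots,\ol{c_m})$. We consider three deviations, none of which changes a role or a guess.

First, player $j+1$ may replace $c_j$ by $\rd{\ol{w_j}}$. Term 2 is active with probability at least $1/9$, so \eqref{eq:bary2} gives
\begin{equation}\label{eq:dev1}
\E\,\dd(c_j,\ol{w_j})^2\le16\kappa+9\kappa^2=o(1).
\end{equation}

Second, player $j$ may replace $(z_j,w_j)$ by $(\rd{\ol{c_j}},0)$. This loses at most $4\kappa$ in term 4, so \eqref{eq:bary2} gives
\begin{equation}\label{eq:dev2}
\E\,\dd(z_j,\ol{c_j})^2\le16\kappa+9(\kappa^2+4\kappa)=o(1).
\end{equation}

Third, player $j$ may keep $z_j$ and replace $w_j$ by $\rd{F_j(z_j,\ol c_{-j})}$. This is a legal action by Lemma~\ref{lem:map}(d). It affects only term 4, which is active with probability at least $3^{-m}$. Hence
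\[
\E\,\dd(w_j,F_j(z))\le3^m\kappa+\E\,\dd\big(\rd{F_j(z_j,\ol c_{-j})},F_j(z)\big)=o(1),
\]
by \eqref{eq:dev2} and Lemma~\ref{lem:map}(a). Recall that $m=1/\beta$ is fixed here.

By the same two facts, $\E\,\dd(w_j,F_j(\ol c))=o(1)$. Then \eqref{eq:bary1} gives $\dd(\ol{w_j},F_j(\ol c))=o(1)$. By \eqref{eq:bary1} and \eqref{eq:dev1}, $\dd(\ol{c_j},\ol{w_j})=o(1)$. Thus $\dist(\ol c,F(\ol c))=o(1)$. A last use of \eqref{eq:dev2} and Lemma~\ref{lem:map}(a) gives $\E\dist(z,F(z))=o(1)$. \qed

\subsection{Proofs of Theorems~\ref{thm:lb} and \ref{thm:lb-all}}

Take the game of Lemma~\ref{lem:game}, with $q$ as large as possible subject to $C_\beta qL^2\le1/(2\sigma)$. For small $\sigma$, this $q$ is large enough for $H$ to exist. Since $\lceil\sigma n\rceil\le2\sigma n$, we can duplicate actions to get an $n$-action game in which every original action has at least $\sigma n$ copies. The uniform distribution on the copies of an action is smooth. So, after merging copies, a weak $\ep_\beta$-approximate $\sigma$-smooth equilibrium becomes an $\ep_\beta$-approximate Nash equilibrium of the original game.

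Suppose an algorithm finds such an equilibrium with $Q$ queries and probability $2/3$. Simulate it with $CQ$ vertex queries, and draw $z$ as in Lemma~\ref{lem:game}(c). If the algorithm succeeded, then by Markov's inequality $\dist(z,F(z))<\beta/32$ with probability at least $9/10$. Query the vertices given by Lemma~\ref{lem:map}(c). On every flow, this procedure queries the sink with probability at least $3/5$. By Lemma~\ref{lem:flow},
\begin{equation}\label{eq:final}
CQ+4>q^m/80.
\end{equation}

In setting (I), $L$ is a constant, so $q=\Omega_m(1/\sigma)$. This proves Theorem~\ref{thm:lb}.

For Theorem~\ref{thm:lb-all}, use setting (II) with $\beta=\gamma/8$. Then $qL^2=O(q^{1+\gamma/2})$, so $q=\Omega_\gamma(\sigma^{-(1-\gamma/2)})$. If $\sigma_0$ is small enough in terms of $\gamma$, then \eqref{eq:final} gives $Q\ge\sigma^{-(1-\gamma)m}$ for all $m\ge m_0(\beta)$. The finitely many smaller $m$ are covered by Theorem~\ref{thm:lb}, after decreasing $\ep$ and $\sigma_0$. \qed

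\subsection{Proof of Proposition~\ref{prop:tremble}}

For $J\subseteq[m]\setminus\{i\}$, let $A_i^J$ be the average of $A_i$ over uniform actions of the players in $J$. This is a table with $n^{m-|J|}$ entries. Let $A_i'=\E_JA_i^J$, where $J$ contains each opponent of $i$ independently with probability $\ep/3$. For large $m$ we have $\Pr(|J|<\ep m/6)\le\ep/12$.

Estimate every entry of every $A_i^J$ with $|J|\ge\ep m/6$ to within $\ep/12$. There are at most $m2^mn^{(1-\ep/6)m}$ such entries. With $O(m\log n/\ep^2)$ random queries for each, all the estimates are accurate with probability $2/3$. They then determine $A'$ to within $\ep/6$. So an exact equilibrium $x'$ of the estimated game is an $(\ep/3)$-approximate equilibrium of $A'$.

Put $x_j=(1-\ep/3)x_j'+(\ep/3)\mu_n$. Then $A_i(a,x_{-i})=A_i'(a,x_{-i}')$ for every action $a$. Hence $x_i'$ is within $\ep/3$ of a best response to $x_{-i}$ in $A$, and $x_i$ is within $2\ep/3$. \qed

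\end{document}
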